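\documentclass[letterpaper, DIV=15]{scrartcl}
\usepackage{amssymb,amsthm,mathtools}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\per}{\mathrm{per}}
\newcommand{\obc}{\mathrm{obc}}
\newcommand{\til}{\mathrm{til}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\LARGE Exact Gaps for a Truncated Pseudopotential\\ and a Uniform Gap without Truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\minisec{Abstract}
We determine the spectral gap of the truncated bosonic Haldane pseudopotential in the thermodynamic limit, for all couplings and for open as well as periodic boundary conditions. It is the minimum of a few explicit algebraic functions. Earlier work gave lower bounds under a restriction on the hopping parameter. We then remove the truncation: on a cylinder of any radius, the full bosonic pseudopotential has a gap of at least $1/200$ of its two-particle gap, for every particle number. In the plane the gap is at least $1/14$.

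{\small\tableofcontents}

\section{Introduction}

The bosonic Laughlin wavefunction
\[
\prod_{j<k}(z_j-z_k)^2\ \prod_j e^{-|z_j|^2/2\ell^2}
\]
models a rapidly rotating Bose gas at half filling. It is a zero-energy state of Haldane's pseudopotential \cite{Haldane}, which here is the contact interaction projected onto the lowest Landau level. A long-standing conjecture asserts that pseudopotentials have a spectral gap above their kernel that is uniform in the particle number; see \cite[Appendix A]{Rougerie}.

On a cylinder of radius $R$ the Landau orbitals are labeled by $x\in\bZ$. With $\alpha=\ell/R$ and bosonic annihilation operators $a_x$, the pseudopotential is
\begin{equation}\label{W}
W=\sum_{m\in\bZ}B_m^*B_m,\qquad B_m=\frac1{\sqrt2}\sum_{x+y=m}\chi(x-y)\,a_xa_y,\qquad \chi(d)=\Big(\frac{2\alpha^2}{\pi}\Big)^{1/4}e^{-\alpha^2d^2/4}.
\end{equation}
Keeping only the terms with $|x-y|\le2$ gives a multiple of
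\begin{equation}\label{H}
\sum_x n_xn_{x+1}+\kappa\sum_xq_x^*q_x,\qquad q_x=a_x^2-\lambda a_{x-1}a_{x+1},\qquad n_x=a_x^*a_x,
\end{equation}
with $\kappa=e^{\alpha^2/2}/4$ and $\lambda=-2e^{-\alpha^2}$. As is customary, we study \eqref{H} for arbitrary $\kappa>0$ and $\lambda\in\mathbb C\setminus\{0\}$.

Warzel and Young \cite{WY} proved uniform lower bounds on the gap of \eqref{H} under a condition on $\lambda$, which they verified for $|\lambda|\le7.4$. They also conjectured the form of the lowest bulk excitation for small $|\lambda|$. The truncated fermionic model is treated in \cite{NWY,WY2}. For the untruncated fermionic model at filling $1/3$, the conjecture was recently proved on the sphere with computer-assisted certificates by OpenAI \cite{OpenAI} and by Scheer and Khalaf \cite{SK}. The constant of \cite{OpenAI} is improved in \cite{Gao}, and thin tori are considered in \cite{SX}. We know of no earlier proof of a uniform gap for the untruncated bosonic model in any geometry.

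\subsection{Main results}

Let $\Lambda=[1,L]$ and let $H_L^\sharp$, $\sharp\in\{\obc,\per\}$, be the operator \eqref{H} on the Fock space over $\Lambda$. For open boundary conditions the first sum runs over $[1,L-1]$ and the second over $\Lambda^\obc=[2,L-1]$. For periodic boundary conditions both run over the ring $\Lambda^\per=\Lambda$. The operator is a direct sum of matrices, one for each particle number. We write $E_1^\sharp(L)$ for the infimum of its nonzero spectrum.

Put $t=|\lambda|^2$ and
\[
\eps_\til=\frac\kappa2\Big(6+t-\sqrt{t^2+12t+4}\Big).
\]
Let $\eps_3,\eps_4,\eps_\partial$ be the lowest eigenvalues of
\begin{gather*}
M_3=\begin{bmatrix}6\kappa&-\kappa\sqrt{6t}\\-\kappa\sqrt{6t}&2+\kappa t\end{bmatrix},\qquad
M_\partial=\begin{bmatrix}2\kappa&-\kappa\sqrt{2t}&0\\-\kappa\sqrt{2t}&3\kappa t&-2\kappa\sqrt t\\0&-2\kappa\sqrt t&2+2\kappa\end{bmatrix},\\
M_4=\begin{bmatrix}1+2\kappa t&-2\kappa\sqrt t&0&0\\-2\kappa\sqrt t&\kappa(2+3t)&-2\kappa\sqrt t&-2\kappa\sqrt t\\0&-2\kappa\sqrt t&2+2\kappa&0\\0&-2\kappa\sqrt t&0&4\kappa\end{bmatrix}.
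\end{gather*}
All four numbers are strictly positive. Define
\[
\Delta^\per=\min\{\eps_\til,\,1,\,\eps_3,\,\eps_4\},\qquad \Delta^\obc=\min\{\Delta^\per,\eps_\partial\}.
\]

\begin{theorem}[OBC Spectral Gap]\label{thm:obc}
For all $\kappa>0$ and $\lambda\ne0$ there is $C<\infty$ such that for all $L\ge8$,
\[
\Delta^\obc\le E_1^\obc(L)\le\Delta^\obc+C/L.
\]
If $\Delta^\obc<\eps_\til$, then $E_1^\obc(L)=\Delta^\obc$.
\end{theorem}

\begin{theorem}[Bulk Spectral Gap]\label{thm:per}
For all $\kappa>0$ and $\lambda\ne0$ there is $C<\infty$ such that for all $L\ge8$,
\[
\Delta^\per\le E_1^\per(L)\le\Delta^\per+C/L.
\]
If $\Delta^\per<\eps_\til$ or if $4$ divides $L$, then $E_1^\per(L)=\Delta^\per$.
\end{theorem}

The proofs are completed in Subsection~\ref{sec:proofs}. For $\kappa>1/2$ and small $t$ the formula gives
\[
\Delta^\per=\eps_4=1-\frac{2\kappa}{2\kappa-1}\,t+\mathcal O(t^2),
\]
with an eigenvector generated by the configuration $101101$. This configuration is the member with $m=r=2$ of the family proposed in \cite[Section 5.3]{WY}, so the gap has the value conjectured there. For open boundary conditions $\Delta^\obc=\eps_\partial=2\kappa t/(\kappa+1)+\mathcal O(t^2)$. As $t\to\infty$, both gaps behave like $\min\{8\kappa,12\}/t$.

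We now turn to \eqref{W}, which is bounded on each $N$-particle space over $\ell^2(\bZ)$. Its nonzero two-particle eigenvalues are
\begin{equation}\label{D}
D_m=\sum_{d\equiv m\ (2)}\chi(d)^2=\sum_{l\in\bZ}(-1)^{lm}e^{-l^2\pi^2/2\alpha^2}.
\end{equation}
They depend only on the parity of $m$, and $D_1\le\min\{1,D_0\}$. A gap valid for all $N$ thus cannot exceed $D_1$.

\begin{theorem}[Gap without Truncation]\label{thm:full}
For every $\alpha>0$ and every particle number,
\[
W^2\ge\frac{D_1}{200}\,W.
\]
Equivalently, $W$ has no spectrum in $(0,D_1/200)$.
\end{theorem}

\begin{cor}[Planar Gap]\label{cor:plane}
Let $W_{\rm pl}$ act on $N$ bosons in the lowest Landau level of the plane as the sum, over all pairs, of the projections onto relative angular momentum zero. For every $N$, it has no spectrum in $(0,1/14)$.
\end{cor}

These two results are proved in Section~\ref{sec:full}. We do not claim that their constants are optimal, and we do not treat the torus or higher pseudopotentials.

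\subsection{Invariant subspaces and the proof strategy}

As in \cite{WY}, we split the Fock space of the truncated model into an invariant space $\cC^\sharp$ of tiling states and its complement. We then compute the lowest positive energy in each part.
\begin{enumerate}
\item On $\cC^\sharp$ the Hamiltonian generates the Glauber dynamics of a one-dimensional hard-core gas. The eigenvalue behind $\eps_\til$ was found on even rings by Lesanovsky \cite{Les}, and Katsura \cite{Kat} proved a gap for that model at small fugacity. In Section~\ref{sec:til} we show that this eigenvalue bounds the gap from below at every fugacity. The argument is a maximum-principle form of path coupling with a weighted metric, cf.\ \cite{BD,LV}.
\item On the complement we follow the idea of \cite{WY} to link each configuration to one with electrostatic energy. In Section~\ref{sec:el} the links are chosen so that nothing is lost on the minimizing clusters.
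\item For \eqref{W} we normal-order $W^2$ and control its three-body part by sums of squares. This strategy goes back to Knabe \cite{Knabe} and was developed for pseudopotentials in \cite{OpenAI,SK}. In particular, squares of operators of the form $a^*B$ appear in \cite{SK}. For bosons we find certificates small enough to be checked by hand. The first covers $\alpha^2\le2\ln2$ and the second covers all remaining radii.
\end{enumerate}

\section{Tilings and their state spaces}\label{sec:tilings}

Throughout Sections~\ref{sec:tilings}--\ref{sec:el} we assume $L\ge8$. Write $e(\mu)=\sum_x\mu_x\mu_{x+1}$ for the electrostatic energy of a configuration $\mu\in\mathbb N_0^\Lambda$. A \emph{split} at $x\in\Lambda^\sharp$ moves two particles from $x$ to $x-1$ and $x+1$. A \emph{merge} at $x$ is the reverse move. If a split at $x$ takes $\mu$ to $\eta$, we join $\mu$ and $\eta$ by an \emph{edge} and set
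\[
T=\kappa\,\Big|\sqrt{\mu_x(\mu_x-1)}\,\psi(\mu)-\lambda\sqrt{\eta_{x-1}\eta_{x+1}}\,\psi(\eta)\Big|^2 .
\]
The \emph{rate} of this edge is $\kappa\mu_x(\mu_x-1)$ at $\mu$ and $\kappa t\,\eta_{x-1}\eta_{x+1}$ at $\eta$. The energy form is
\begin{equation}\label{form}
\langle\psi,H_L^\sharp\psi\rangle=\sum_\mu e(\mu)|\psi(\mu)|^2+\sum_{\rm edges}T.
\end{equation}

We call $\mu$ \emph{free} if $e(\mu)=0$. A \emph{pile} is a site with at least two particles, and it is \emph{mobile} if it lies in $\Lambda^\sharp$. A \emph{close pair} consists of two occupied sites at distance two, at least one of which is a pile. A \emph{tiling configuration} is a free configuration that has no close pair, no mobile pile with three or more particles, and no two piles at distance three. These are the configurations of the domino tilings in \cite{WY}. Let $\cC^\sharp$ be their closed span. A \emph{root} is a tiling configuration without mobile piles.

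For a finite graph $G$ and $r>0$, let $\pi(I)\propto r^{|I|}$ be the hard-core measure on its independent sets. Put $A_x(I)=1$ if $x\notin I$ and $I\cup\{x\}$ is independent, and $A_x(I)=0$ otherwise. If $A_x(I)=1$, write $\nabla_xf(I)=f(I\cup\{x\})-f(I)$. The operator
\[
\cL f(I)=\sum_{x\in I}\big(f(I)-f(I\setminus\{x\})\big)-r\sum_xA_x(I)\nabla_xf(I)
\]
is self-adjoint in $\ell^2(\pi)$. Its quadratic form is $\cE(f,f)=r\sum_x\pi(A_x|\nabla_xf|^2)$, and its kernel consists of the constants.

\begin{lem}[Tiling Spaces]\label{lem:til}
No edge joins a tiling configuration to a non-tiling configuration. The restriction of $H_L^\sharp$ to $\cC^\sharp$ is unitarily equivalent to the direct sum, over all roots $R$, of the operators $2\kappa\cL$ with $r=t/2$ on graphs $G_R$. Each $G_R$ is a disjoint union of paths, except that $G_R$ is a cycle of length $L/2$ if $R$ is an alternating configuration $1010\cdots10$ on the ring.
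\end{lem}

\begin{proof}
Let $G_R$ have the vertices $x\in\Lambda^\sharp$ with $R_{x-1}=R_{x+1}=1$, two of them being adjacent if they are at distance two. Merging at all sites of an independent set $I$ gives a tiling configuration. Indeed, for $x\in I$ the sites $x\pm1$ and $x\pm2$ are then empty. Moreover $x\pm3$ is not a pile, since otherwise $R$ would have a particle at $x\pm2$ or a close pair.

Conversely, splitting all mobile piles of a tiling configuration gives a root $R$, and the positions of these piles form an independent set of $G_R$. Tiling configurations therefore correspond bijectively to pairs $(R,I)$. The available splits remove a vertex from $I$, and the available merges add a vertex with $A_x(I)=1$. This proves the first claim. With $\psi(R,I)=(\lambda/\sqrt2)^{|I|}f(I)$, the edge between $I$ and $I\cup\{x\}$ contributes $2\kappa\,r^{|I|+1}|\nabla_xf(I)|^2$ to \eqref{form}, which proves the second.
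\end{proof}

\section{Proof of the sharp gap in the tiling space}\label{sec:til}

Put
\[
g=\tfrac12\Big(3+r-\sqrt{r^2+6r+1}\Big)\in(0,1),\qquad c=\frac r{2+2r-g}\in(0,\tfrac12).
\]
Then $2\kappa g=\eps_\til$ for $r=t/2$. From $g^2-(3+r)g+2=0$ one obtains
\begin{equation}\label{gc}
g=1-r+2rc,\qquad (1+r)(\tfrac12-c)=g(\tfrac12-c)+c.
\end{equation}

\begin{theorem}[Hard-Core Gap]\label{thm:hc}
On a disjoint union of paths, or on a cycle of length at least four, every nonzero eigenvalue of $\cL$ is at least $g$. On an even cycle, $g$ is an eigenvalue. On a path with $n$ vertices the gap is at most $g+2c(1+r)^3(1-2c)^{-2}/n$.
\end{theorem}

\begin{proof}
Label the vertices of each component consecutively. Let $m_x$ be the number of neighbors of $x$ that are missing, and put $A_y=0$ for a missing vertex $y$. Let $I^y$ be $I$ with the occupation of $y$ reversed, and let $\rho_y(I)$ be $1$ for $y\in I$ and $rA_y(I)$ otherwise. For $A_x(I)=1$, comparing the terms of $\cL f(I\cup\{x\})$ and $\cL f(I)$ gives
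\begin{equation}\label{comm}
\nabla_x\cL f=(1+r)\nabla_xf+r\sum_{y=x\pm1}A_y\nabla_yf+\sum_{y\notin\{x,x\pm1\}}\rho_y\big(\nabla_xf-\nabla_xf(I^y)\big),
\end{equation}
where the argument is $I$ unless indicated. Define $w_x=1-2c+c(A_{x-1}+A_{x+1})>0$. We claim that for $A_x(I)=1$,
\begin{equation}\label{weight}
(1+r)w_x-r\sum_{y=x\pm1}A_yw_y+\sum_{y\notin\{x,x\pm1\}}\rho_y\big(w_x-w_x(I^y)\big)=gw_x+cm_x.
\end{equation}
Write $w_x$ as the sum of the two halves $\frac12-c+cA_{x\pm1}$. Both sides of \eqref{weight} split accordingly. For the right half there are three cases, and in each we use \eqref{gc}.
\begin{itemize}
\item If $x+1$ is missing, the contribution to the left side is $(1+r)(\frac12-c)=g(\frac12-c)+c$.
\item If $x+2\in I$, it is $(1+r)(\frac12-c)-c=g(\frac12-c)$.
\item If $A_{x+1}=1$, it is $\frac12(1+r)-r(1-c+cA_{x+2})+rcA_{x+2}=\frac g2$.
\end{itemize}
The left half is symmetric, so \eqref{weight} holds.

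Let $f$ be a real eigenfunction with eigenvalue $E>0$. It is not constant, so we may scale it such that $|\nabla_yf|\le w_y$ everywhere and $\nabla_xf(I)=w_x(I)$ for some $x$ and $I$. At this point \eqref{comm} and \eqref{weight} give $Ew_x\ge gw_x$. Hence $E\ge g$.

On a path or an even cycle let $i_x$ be the indicator of $x\in I$, with $i_x=0$ for missing vertices, and put
\[
F=\sum_x(-1)^x\big((1-cm_x)i_x+c\,i_{x-1}i_{x+1}\big).
\]
Then $\nabla_xF=(-1)^xw_x$, and so $\nabla_x\cL F=(-1)^x(gw_x+cm_x)$. On an even cycle $\cL F-gF$ is therefore constant, and $g$ is an eigenvalue. On a path, the trial function $\cL^{1/2}F$ bounds the gap by
\[
\frac{\cE(F,\cL F)}{\cE(F,F)}=g+c\,\frac{\sum_xm_x\pi(A_xw_x)}{\sum_x\pi(A_xw_x^2)}.
\]
The last claim follows from $\sum_xm_x=2$, $1-2c\le w_x\le1$ and $\pi(A_x)\ge(1+r)^{-3}$.
\end{proof}

\section{Sharp electrostatic estimates}\label{sec:el}

\begin{theorem}[Energy outside the Tiling Space]\label{thm:el}
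The bottom of the spectrum of $H_L^\sharp$ on $(\cC^\sharp)^\perp$ is
\[
\eps=\begin{cases}\min\{1,\eps_3,\eps_4\},&\sharp=\per,\\ \min\{1,\eps_3,\eps_4,\eps_\partial\},&\sharp=\obc.\end{cases}
\]
\end{theorem}

\subsection{The minimizing clusters}

Extended by zeros, each of the following sets of non-tiling configurations is closed under splits and merges. For the last one we take open boundary conditions and place it at the left end of $\Lambda$:
\begin{gather*}
\{11\},\qquad\{030,\,111\},\qquad\{101101,\ 020101,\,101020,\ 012001,\,100210,\ 020020\},\\
\{20020,\,20101,\,12001\}.
\end{gather*}
On each set the phase of $\lambda$ is removed by multiplying a basis vector by $\lambda/|\lambda|$ for every merge. The Hamiltonian then acts as $1$ on the first set, as $M_3$ on the second, as $M_4$ on the reflection-symmetric vectors of the third, and as $M_\partial$ on the fourth. So $\eps$ is an eigenvalue on $(\cC^\sharp)^\perp$.

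Moreover $\eps>0$. By \eqref{form} a null vector vanishes on the configurations that are not free, and the edge terms propagate this to the whole set.

The matrices $M_3-\eps$, $M_4-\eps$ and, for open boundary conditions, $M_\partial-\eps$ are non-negative. The entries $6\kappa-\eps$, $4\kappa-\eps$ and, in the open case, $2\kappa-\eps$ are strictly positive, because their rows contain nonzero off-diagonal entries. Put
\[
G=\frac{2\kappa t(2-\eps)}{2\kappa+2-\eps},\qquad S=\frac{\kappa t\eps}{4\kappa-\eps},\qquad S_\partial=\frac{\kappa t\eps}{2\kappa-\eps},\qquad d=G-S-\eps,
\]
where $S_\partial$ is used only in the open case. Taking Schur complements yields
\begin{align}
\frac{\kappa t\eps}{6\kappa-\eps}&\le2-\eps,\label{S3}\\
2\kappa+d>0,\qquad\frac{\kappa td}{2\kappa+d}&\ge-\frac{1-\eps}2,\label{S4}\\
G-S_\partial-\eps&\ge0\qquad(\sharp=\obc).\label{Sb}
\end{align}

\subsection{Proof of Theorem~\ref{thm:el}}

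It remains to prove the lower bound. Let $\psi$ be finitely supported on non-tiling configurations, and abbreviate $[\mu]=|\psi(\mu)|^2$. Suppose an edge has rate $a$ at $\mu$ and rate $b$ at $\eta$. Then $T\ge(\sqrt{a[\mu]}-\sqrt{b[\eta]})^2$, and minimizing over $[\mu]$ gives
\begin{equation}\label{edge}
T+s[\mu]\ge\frac{bs}{a+s}\,[\eta]\qquad\text{whenever }a+s>0.
\end{equation}
The free non-tiling configurations fall into four disjoint types.
\begin{itemize}
\item[I.] Some close pair contains a mobile pile.
\item[I$'$.] There is a close pair, but none contains a mobile pile. This occurs only in the open case.
\item[II.] There is no close pair, and some mobile pile has at least three particles.
\item[III.] None of the above holds, and there are two piles at distance three.
\end{itemize}
We compensate the term $-\eps[\mu]$ of each such $\mu$ by edge terms, using no edge twice.

\emph{Type III.} Choose two piles at distance three, both mobile if possible. If both are mobile, splitting either one gives a configuration of type I. Call these $\eta$ and $\eta'$. The rates are $2\kappa$ and $\kappa t$, so \eqref{edge} with $s=-\eps/2$ gives
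\[
T+T'-\eps[\mu]\ge-S[\eta]-S[\eta'].
\]
Otherwise exactly one of the piles is mobile. Splitting it gives a configuration $\eta$ of type I$'$, and $T-\eps[\mu]\ge-S_\partial[\eta]$.

No $\eta$ is charged twice in this step. Suppose $\eta$ arises by a split at $x$, with the other pile at $x+3$, say. Any configuration of type III that charges $\eta$ is obtained from $\eta$ by merging two singly occupied sites. This merge must destroy the close pair $(x+1,x+3)$, so it involves $x+1$ but not $x+3$. Hence it takes place at $x$.

\emph{Types I and I$'$.} Choose a close pair according to the rule
\begin{itemize}
\item[(R1)] if possible, its right site is a pile.
\end{itemize}
Merging at its midpoint gives a configuration $\eta$ with $e(\eta)\ge2$. We call this a \emph{merge edge}. Its rate is at least $2\kappa t$ at $\mu$ and equals $2\kappa$ at $\eta$. By \eqref{edge}, with the roles of $\mu$ and $\eta$ exchanged,
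\[
T\ge G[\mu]-(2-\eps)[\eta].
\]
For type I$'$ the total coefficient of $[\mu]$ is now non-negative by \eqref{Sb}. For type I it is at least $d$. In that case choose a mobile pile in some close pair, according to the rule
\begin{itemize}
\item[(R2)] if possible, the site two steps to its right is occupied.
\end{itemize}
Splitting it gives a configuration $\eta$ with $e(\eta)\ge1$. We call this a \emph{light edge}. Its rate is at least $2\kappa$ at $\mu$ and equals $\kappa t$ at $\eta$. By \eqref{edge}, \eqref{S4} and $\eps\le1$,
\[
T+d[\mu]\ge-\tfrac12(1-\eps)[\eta].
\]

\emph{Type II.} Split a mobile pile with at least three particles. This \emph{heavy edge} has rate at least $6\kappa$ at $\mu$ and rate $\kappa t$ at its other end $\eta$, where $e(\eta)\ge2$. By \eqref{edge} and \eqref{S3},
\[
T-\eps[\mu]\ge-(2-\eps)[\eta].
\]

For $\eta$ with $e(\eta)\ge1$, let $k(\eta)$ count the merge and heavy edges that end at $\eta$, and let $k'(\eta)$ count the light edges. Adding the above estimates gives
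\[
\langle\psi,(H_L^\sharp-\eps)\psi\rangle\ge\sum_{e(\eta)\ge1}\Big(e(\eta)-\eps-k(\eta)(2-\eps)-\tfrac12k'(\eta)(1-\eps)\Big)[\eta].
\]
The bracket is affine in $\eps\in[0,1]$. The next lemma shows that it is non-negative at $\eps=0$. It also implies $k(\eta)\le e(\eta)-1$, which is non-negativity at $\eps=1$. The theorem follows. \qed

\begin{lem}[Counting]
If $e(\eta)\ge1$, then $2k(\eta)+\frac12k'(\eta)\le e(\eta)$.
\end{lem}

\begin{proof}
A \emph{bond} is a pair of adjacent occupied sites of $\eta$. Traversed backwards, each counted edge leads to a free configuration, so it empties a site of every bond. For a merge edge the backward move splits a site with exactly two particles. For the other edges it merges two sites with exactly one particle each. Fix a bond. A doubly occupied site of it thus accounts for at most one merge edge, and a singly occupied site for at most two other edges. All counted edges arise in this way.

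Suppose first that a heavy edge ends at $\eta$. Then all bonds lie in a pattern $0,1,n-2,1,0$ with $n\ge3$. The only other move that can destroy both bonds is a split of the middle site, and it requires $n=4$. So either $k=1$, $k'=0$ and $e\ge2$, or $k=2$, $k'=0$ and $e=4$. From now on assume that no heavy edge ends at $\eta$.

If $k=0$, then $k'\le4$. If moreover $e=1$, the bond lies in a pattern $0110$ and $k'\le2$. The claim holds in both cases.

If $k\ge1$, all bonds lie in a pattern $0,i,2,j,0$, and $e=2(i+j)$. Either $k\le2$ and $k'=0$, or $k=1$ and $k'\le2$. This suffices if $e\ge4$. If $e=2$, there is a single bond and $k=1$, and we must show $k'=0$. A light edge would force one of the patterns $10120$ or $02101$.

In the first pattern, the merge edge comes from $10201$ by merging the right pair. This violates (R1). In the second, the light edge comes from $02020$ by splitting the right pile. The site two steps to the right of that pile is empty, because $\eta$ has only one bond. The left pile is mobile, because the merge edge acts there. This violates (R2).
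\end{proof}

\subsection{Proof of Theorems~\ref{thm:obc} and~\ref{thm:per}}\label{sec:proofs}

By Lemma~\ref{lem:til} and Theorem~\ref{thm:hc}, the gap in $\cC^\sharp$ is at least $\eps_\til$. The root consisting of $n+1$ copies of $10$ followed by zeros, with $n=\lfloor L/2\rfloor-2$, gives a path with $n$ vertices. So this gap is at most $\eps_\til+C/L$. On a ring whose length is divisible by $4$, an alternating root gives an even cycle, and the gap equals $\eps_\til$. Finally, $E_1^\sharp(L)$ is the minimum of this gap and the number $\eps$ of Theorem~\ref{thm:el}. \qed

\section{Proof of the uniform gap without truncation}\label{sec:full}

The notation of this section is independent of Sections~\ref{sec:tilings}--\ref{sec:el}.

\subsection{Normal ordering and basic inequalities}

Since $W$ is bounded at fixed particle number, it suffices to consider a finite linear combination $\Psi$ of occupation states. Put $\Phi_m=B_m\Psi$, so that $\langle\Psi,W\Psi\rangle=\sum_m\|\Phi_m\|^2$. Write
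\[
f_M(n)=a_y\Phi_m,\qquad M=m+y,\quad n=2y-m.
\]
Then $n\equiv m\pmod2$ and $n\equiv-M\pmod3$. Sums over $n$ at fixed $M$ are restricted by the second condition. For a real symmetric kernel $K$ on $\bZ^2$ define
\begin{equation}\label{T}
\begin{aligned}
T[K]&=\sum_{x,x',y}K(x-y,x'-y)\,\langle a_{x'}\Phi_{x+y},a_x\Phi_{x'+y}\rangle\\
&=\sum_M\sum_{n,n'}K\Big(\frac{2n+n'}3,\frac{n+2n'}3\Big)\langle f_M(n),f_M(n')\rangle.
\end{aligned}
\end{equation}
Thus the entry $K(a,b)$ couples $n=2a-b$ to $n'=2b-a$.

Let $P$ project onto the two-particle functions of the form $\chi(x-y)u(x+y)$, and put $\Pi=\sum_{i<j}P_{ij}$. Then $W\ge D_1\Pi$.

\begin{lem}[Basic Relations]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(i)] $\|W\Psi\|^2\ge\sum_mD_m\|\Phi_m\|^2+2T[\chi\otimes\chi]+D_1\sum_m\langle\Phi_m,\Pi\Phi_m\rangle$.
\item[(ii)] For real $\theta\in\ell^2(\bZ)$, and with any finite family of vectors in place of $(\Phi_m)$,
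\[
T[\theta\otimes\theta]+\sum_m\Big(\sum_{d\equiv m\,(2)}\theta(d)^2\Big)\|\Phi_m\|^2\ge0.
\]
\item[(iii)] $\sum_nn\,e^{-\alpha^2n^2/12}f_M(n)=0$ for every $M$.
\item[(iv)] If $\varphi(x)\propto e^{-(\alpha x-\xi)^2/2+i\eta x}$ with $\xi,\eta\in\bR$, then $a(\varphi)^*a(\varphi)\le\|\varphi\|^2(1+\Pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Insert
\[
B_mB_{m'}^*=D_m\delta_{mm'}+2\sum_y\chi(m-2y)\chi(m'-2y)\,a^*_{m'-y}a_{m-y}+B_{m'}^*B_m
\]
into $\|W\Psi\|^2=\sum_{m,m'}\langle\Phi_m,B_mB_{m'}^*\Phi_{m'}\rangle$. As the $B_m$ commute, the last term gives $\sum_m\langle\Phi_m,W\Phi_m\rangle$.

(ii) The left side equals $\sum_y\|\sum_x\theta(x-y)a_x^*\Phi_{x+y}\|^2$.

(iii) The sum is proportional to
\[
\sum_{x+x'+y=M}(2y-x-x')\,e^{-\alpha^2(x^2+x'^2+y^2)/2}a_xa_{x'}a_y\Psi,
\]
which vanishes on symmetrizing in $x,x',y$.

(iv) The function $\varphi\otimes\varphi$ lies in the range of $P$. The number operator $\mathcal N$ of the normalized mode $\varphi$ therefore satisfies $\Pi\ge\frac12\mathcal N(\mathcal N-1)\ge\mathcal N-1$.
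\end{proof}

\subsection{Wide cylinders}\label{sec:wide}

Assume $\alpha^2\le2\ln2$, so that $Y:=\pi^2/\alpha^2\ge7.1$. Put $\delta=\alpha/\sqrt2$ and $\delta'=\alpha/\sqrt6$. Let $h_k$ be the normalized Hermite functions and $\theta_k(d)=\sqrt{2\delta}\,h_k(\delta d)$, so that $\theta_0=\chi$. Define
\[
X_j=3\delta'\sum_M\Big\|\sum_nh_j(\delta'n)f_M(n)\Big\|^2\ge0.
\]
These numbers are bounded in $j$, since the sums are finite and $|h_j|\le1$. Lemma~\ref{lem:basic}(iii) says that $X_1=0$.

\begin{lem}[Three-Body Terms]\label{lem:three}
For $k\ge0$,
\begin{equation}\label{u}
T[\theta_k\otimes\theta_k]=\sum_{j\ge0}u_k(j)X_j,\qquad u_k(j)=\Big(-\frac12\Big)^j2^{-k}\sum_i(-3)^i\binom ji\binom ki.
\end{equation}
For $q\ge0$, with $\beta_q(j)=\binom qj(1/3)^j(2/3)^{q-j}$ and $Z=\sum_{l\in\bZ}e^{-l^2Y}$,
\begin{equation}\label{G}
\frac23\sum_j\beta_q(j)X_j\le Z\sum_m\langle\Phi_m,(1+\Pi)\Phi_m\rangle.
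\end{equation}
\end{lem}

\begin{proof}
Mehler's formula states that for $|\sigma|<1$,
\[
\sum_k\sigma^kh_k(X)h_k(X')=\frac1{\sqrt{\pi(1-\sigma^2)}}\exp\Big(-\frac{1-\sigma}{1+\sigma}\frac{(X+X')^2}4-\frac{1+\sigma}{1-\sigma}\frac{(X-X')^2}4\Big).
\]
For $a=(2n+n')/3$ and $b=(n+2n')/3$ we have $\delta(a+b)=\sqrt3\,\delta'(n+n')$ and $\delta(a-b)=\delta'(n-n')/\sqrt3$. Applying the formula on both sides verifies
\[
\sum_k\sigma^k\theta_k(a)\theta_k(b)=3\delta'\sum_j\frac2{2-\sigma}\Big(\frac{2\sigma-1}{2-\sigma}\Big)^jh_j(\delta'n)h_j(\delta'n').
\]
Comparing the coefficients of $\sigma^k$ gives \eqref{u}.

For $z=(\xi,\eta)\in\bR\times[0,2\pi/\alpha)$ and $dz=d\xi\,d\eta/\pi$, put
\[
A_z=\sqrt\alpha\sum_ye^{i\alpha\eta y}h_0(\alpha y-\xi)\,a_y,\qquad\Phi_z=\sqrt\delta\sum_me^{i\alpha\eta m}h_q(\delta m-\sqrt2\xi)\,\Phi_m.
\]
By Lemma~\ref{lem:basic}(iv) and Poisson summation, $A_z^*A_z\le Z(1+\Pi)$. Also $\int\langle\Phi_z,O\Phi_z\rangle\,dz=\sum_m\langle\Phi_m,O\Phi_m\rangle$ for $O=1+\Pi$. A rotation of the two oscillator coordinates gives
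\[
h_0(\alpha y-\xi)\,h_q(\delta m-\sqrt2\xi)=\sum_{j=0}^q(-1)^j\sqrt{\beta_q(j)}\;h_j(\delta'n)\,h_{q-j}\big(\alpha M/\sqrt3-\sqrt3\,\xi\big).
\]
The $\eta$-integral separates different $M$, and the $\xi$-integral separates different $j$. Hence $\int\|A_z\Phi_z\|^2dz=\frac23\sum_j\beta_q(j)X_j$, which proves \eqref{G}.
\end{proof}

We apply Lemma~\ref{lem:basic}(ii) to $\theta_2,\dots,\theta_6$ with the weights
\[
(c_2,\dots,c_6)=(0.3344,\ 0.2328,\ 0.1056,\ 0.0352,\ 0.0064).
\]
We apply \eqref{G} with the weights $0.2\,\delta_{q,9}+0.013\binom{q+15}{15}4^{-16}(3/4)^q$, whose sum is $0.213$. The second part is a negative binomial distribution, and
\[
\sum_q\binom{q+15}{15}4^{-16}(3/4)^q\beta_q(j)=\binom{j+15}{15}2^{-16-j}.
\]
Subtracting the resulting non-negative quantities from the right side of Lemma~\ref{lem:basic}(i) yields
\begin{equation}\label{master}
\|W\Psi\|^2\ge\sum_m\gamma_m\|\Phi_m\|^2+\sum_{j\ne1}2^{-j}\big(\Gamma(j)-(-1)^jQ(j)\big)X_j+(D_1-0.213Z)\sum_m\langle\Phi_m,\Pi\Phi_m\rangle,
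\end{equation}
where
\begin{align*}
\gamma_m&=D_m-\sum_kc_k\sum_{d\equiv m\,(2)}\theta_k(d)^2-0.213Z,\\
\Gamma(j)&=0.2\Big(\frac23\Big)^{10}\binom9j+\Gamma_0\binom{j+15}{15},\qquad\Gamma_0=0.013\cdot\tfrac23\cdot2^{-16},\\
10^4Q(j)&=-18795-8610j+20070\tbinom j2-18495\tbinom j3+11016\tbinom j4-4131\tbinom j5+729\tbinom j6.
\end{align*}
Here $Q(j)=(-2)^j\sum_kc_ku_k(j)-2$. Since $Z<1.0017$ and $D_1\ge1-2e^{-Y/2}>0.94$, the last term of \eqref{master} is non-negative.

\emph{The three-body term.} We show $(-1)^jQ(j)\le\Gamma(j)$ for $j\ne1$. For $j\le13$ this is read off from the table, which lists a lower bound on $10^4\Gamma(j)$ whenever $(-1)^jQ(j)>0$.
\[
\begin{array}{c|ccccccc}
j&0&2&3&4&5&6&7\\\hline
10^4Q&-18795&-15945&-2910&4221&4854&1878&-1008\\
10^4\Gamma\ge&&&2913&4370&&2913&1248
\end{array}
\]
\[
\begin{array}{c|cccccc}
j&8&9&10&11&12&13\\\hline
10^4Q&-1239&1401&4293&2226&-11631&-44028\\
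10^4\Gamma\ge&&&4322&&&49514
\end{array}
\]
For $j\ge14$ expand in the non-negative numbers $\binom{j-14}i$. The coefficients of $10^4Q$ for $i=0,\dots,6$ are
\[
-99204,\ -76524,\ -10359,\ 25164,\ 19521,\ 6075,\ 729.
\]
By Vandermonde's identity, those of $10^4\Gamma$ are $10^4\Gamma_0\binom{29}{15-i}\ge0$. For $i=0,\dots,6$ they exceed
\[
102565,\ 102565,\ 89745,\ 68628,\ 45752,\ 26488,\ 13244.
\]
Hence $|Q(j)|\le\Gamma(j)$ for all $j\ge14$.

\emph{The two-body term.} With the Laguerre polynomials $L_k$ one has $\int h_k(\xi)^2e^{is\xi}d\xi=e^{-s^2/4}L_k(s^2/2)$. Poisson summation gives
\begin{equation}\label{gamma}
\gamma_m=0.2856-0.213Z-2\sum_{l\ge1}(-1)^{lm}e^{-l^2Y/2}\,U(l^2Y),\qquad U=\sum_kc_kL_k-1.
\end{equation}
The derivatives of $U$ of orders $0,\dots,6$ at $0$ are
\[
-0.2856,\ -2.004,\ 2.1144,\ -1.1352,\ 0.3776,\ -0.0736,\ 0.0064.
\]
At $7.1$ their absolute values are bounded by
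\[
(b_0,\dots,b_6)=(1.117,\ 0.09,\ 0.141,\ 0.073,\ 0.017,\ 0.029,\ 0.0064).
\]
Thus $|U(7.1+s)|\le\bar U(s):=\sum_ib_is^i/i!$ for $s\ge0$. Since $b_i\le1.117\cdot2^{-i}$, we have $\bar U(s)\le1.117e^{s/2}$. The term $l=1$ in \eqref{gamma} is therefore at most $2.234\,e^{-3.55}<0.0642$ in absolute value.

For $l\ge2$ we use that $e^{-s/2}\bar U(s)$ decreases for $s\ge12$, that $\bar U(21.3)<2190$, and that $\bar U(s)/s^6$ decreases. These terms contribute at most
\[
4380\,e^{-14.2}\sum_{l\ge2}\Big(\frac{l^2-1}3\Big)^6e^{-3.55(l^2-4)}<0.003.
\]
Consequently $\gamma_m\ge0.2856-0.2134-0.0642-0.003=0.005$, and \eqref{master} gives
\begin{equation}\label{wide}
W^2\ge\min\{\gamma_0,\gamma_1\}\,W\ge\tfrac1{200}W\qquad(\alpha^2\le2\ln2).
\end{equation}

\subsection{Thin cylinders}\label{sec:thin}

Now assume $p:=e^{-\alpha^2/2}\le1/2$. The inequality of Theorem~\ref{thm:full} is unchanged when $\chi$ is multiplied by a constant, so in this subsection we take $\chi(d)=p^{d^2/2}$. Then $2p\le D_1\le2.01p$.

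Put $\tilde\Phi_m=\Phi_m$ for even $m$ and $\tilde\Phi_m=p^{1/2}\Phi_m$ for odd $m$. Let $F_M(n)$ and $\tilde T$ be defined like $f_M(n)$ and $T$, with $\tilde\Phi$ in place of $\Phi$. Then $T[\chi\otimes\chi]=\tilde T[\tau\otimes\tau]$, where $\tau(d)=p^{2\lfloor d^2/4\rfloor}$. The values of $\tau$ at $0,1,2,3,4,5$ are $1,1,p^2,p^4,p^8,p^{12}$. Define
\[
\theta(-1)=\theta(0)=0,\qquad\theta(1)=\frac2{\sqrt5},\qquad\theta(k)=\frac{\tau(k)}{\sqrt5},\qquad\theta(-k)=\sqrt5\,\tau(k)\quad(k\ge2),
\]
and let $\check\theta(d)=\theta(-d)$. The kernel $K=2\tau\otimes\tau-\theta\otimes\theta-\check\theta\otimes\check\theta$ is symmetric and satisfies $K(-a,-b)=K(a,b)$. For $k,k'\ge2$ its entries are
\begin{gather*}
K(0,a)=2\tau(a),\qquad K(1,-1)=2,\qquad K(1,1)=1.2,\qquad K(1,k)=1.6\,\tau(k),\\
K(k,k')=-3.2\,\tau(k)\tau(k'),\qquad K(1,-k)=K(k,-k')=0.
\end{gather*}
Lemma~\ref{lem:basic}(i), together with (ii) for $\theta$ and $\check\theta$, gives
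\begin{equation}\label{master2}
\|W\Psi\|^2\ge0.474\sum_{m\text{ even}}\|\tilde\Phi_m\|^2+0.367\sum_{m\text{ odd}}\|\tilde\Phi_m\|^2+\tilde T[K]+2p\sum_m\langle\Phi_m,\Pi\Phi_m\rangle.
\end{equation}
The two constants are lower bounds on $1-8.4\sum_{k\ge2\text{ even}}\tau(k)^2$ and $0.4-8.4\sum_{k\ge3\text{ odd}}\tau(k)^2$.

\begin{lem}[Remainder]\label{lem:rem}
There are weights $\omega(n)\ge0$ such that
\[
\tilde T[K]\ge-\sum_{M,n}\omega(n)\|F_M(n)\|^2,\qquad\sum_{n\text{ even}}\omega(n)\le0.48p,\qquad\sum_{n\text{ odd}}\omega(n)\le0.2.
\]
\end{lem}

\begin{proof}
Fix $M$ and write $F_n=F_M(n)$. A product of two vectors denotes the real part of their inner product. We collect three contributions to $\omega$. Each is bounded by an expression that is still increasing on $(0,\frac12]$ after division by $p$. It therefore suffices to evaluate the even and odd totals at $p=\frac12$.

\emph{Entries with $\max\{|a|,|b|\}\ge4$.} By Cauchy--Schwarz, each ordered pair $(a,b)$ contributes $|K(a,b)|$ to $\omega(2a-b)$, and $2a-b$ has the parity of $b$. The sums of $\tau(k)$ over even and odd $k\ge4$ are at most $t_0=0.00392$ and $t_1=0.000245$. For $k\ge4$, the sums of $|K(a,k)|/\tau(k)$ over even and odd $a$ are at most $s_0=2.813$ and $s_1=1.801$. The total for parity $i$ is at most $2t_i(s_0+s_1)+2(t_0+t_1)s_i$. This is less than $0.06$ for even $n$ and less than $0.018$ for odd $n$.

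\emph{Remaining entries, $n\equiv1\pmod 3$.} These give the form
\[
R=1.2F_1^2+4F_1F_{-2}-3.2p^4F_{-2}^2+4p^2F_{-2}F_4+3.2p^4F_1F_{-5}-6.4p^6F_1F_4.
\]
Lemma~\ref{lem:basic}(iii) reads $\sum_n\ell_nF_n=0$, where $\ell_n=np^{(n^2-1)/6}$ for odd $n$ and $\ell_n=np^{(n^2+2)/6}$ for even $n$. The first terms are
\[
F_1-2pF_{-2}+4p^3F_4-5p^4F_{-5}+7p^8F_7-8p^{11}F_{-8}+\dots=0.
\]
Put
\[
u=F_1,\qquad y=p^2F_4,\qquad w=\sum_{|n|\ge5}\ell_nF_n,\qquad w'=\sum_{|n|\ge7}\ell_nF_n.
\]
Then $v:=2pF_{-2}=u+4py+w$, and
\[
R=1.2u^2+\tfrac2p\,v(u+y)-0.8p^2v^2-6.4p^4uy-0.64uw+0.64uw'.
\]
We use $0.64uw'\ge-0.2u^2-0.512w'^2$ and
\[
\tfrac2p(u+w)(u+y)+\tfrac1p(y^2+w^2)=\tfrac1p\big(u^2+(u+y+w)^2\big)\ge2u^2+2(u+y+w)^2.
\]
This gives
\begin{equation}\label{R}
R+\big(\tfrac1p-1\big)y^2+\big(\tfrac1p-\tfrac54\big)w^2+0.512w'^2\ge R',
\end{equation}
where
\[
R'=3u^2+2(u+y+w)^2+8uy+7y^2-1.25w^2-0.8p^2v^2-6.4p^4uy-0.64uw.
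\]
In the variables $(u+y+0.3w,\ y,\ w)$, the symmetric matrix of $R'$ has the upper triangle
\[
\begin{bmatrix}
5-0.8p^2&1+0.8p^2-3.2p^3-3.2p^4&0.18-0.56p^2\\
&2-0.8p^2+6.4p^3-6.4p^4&0.02+0.56p^2-2.24p^3+0.96p^4\\
&&0.192-0.392p^2
\end{bmatrix}.
\]
For $p\le\frac12$ the diagonal entries are at least $4.8$, $1.8$ and $0.094$. The entries $(1,2)$, $(1,3)$ and $(2,3)$ are at most $1.2$, $0.18$ and $0.26$ in absolute value. Since
\[
2.4|ab|\le1.8a^2+0.8b^2,\qquad0.36|ac|\le2a^2+0.0162c^2,\qquad0.52|bc|\le b^2+0.0676c^2,
\]
we conclude $R'\ge0$.

It remains to bound the terms added in \eqref{R}. The first is $p^3(1-p)F_4^2$. By Cauchy--Schwarz,
\[
w^2\le\sum_{|n|\ge5}|\ell_n|\cdot\sum_{|n|\ge5}|\ell_n|F_n^2,
\]
and likewise for $w'$. At $p=\frac12$, the sums of $|\ell_n|$ over even and odd $|n|\ge5$ are at most $0.004$ and $0.34$. Over $|n|\ge7$ they are at most $0.004$ and $0.028$. The even total is therefore at most $0.0625+(0.258+0.017)\cdot0.004<0.064$. The odd total is at most $0.258\cdot0.34+0.017\cdot0.028<0.0885$. The case $n\equiv2\pmod3$ is the mirror image, so together we obtain $0.128$ and $0.177$.

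\emph{Remaining entries, $n\equiv0\pmod3$.} With $S_\pm=F_3\pm F_{-3}$ and $S'_\pm=F_6\pm F_{-6}$, these give
\[
2F_0^2+3.2p^2F_0S_++S_+^2-S_-^2-1.6p^8(S_+^2+S_-^2)+2p^4(S_+S_+'-S_-S_-').
\]
Since $2F_0^2+3.2p^2F_0S_+\ge-0.08S_+^2$, this is at least
\[
0.9S_+^2+2p^4S_+S_+'-1.01S_-^2-2p^4S_-S_-'\ge-2.01S_-^2-2.23p^8(F_6^2+F_{-6}^2).
\]
Here Lemma~\ref{lem:basic}(iii) reads
\[
S_-=-2p^5(F_6-F_{-6})-3p^{12}(F_9-F_{-9})-4p^{23}(F_{12}-F_{-12})-\cdots.
\]
The absolute values of the coefficients sum to at most $0.1251$ over even $n$ and $0.0015$ over odd $n$. By Cauchy--Schwarz, the even total is at most $4.46\cdot2^{-8}+2.01\cdot0.127\cdot0.1251<0.05$, and the odd total is less than $0.001$.

At $p=\frac12$ the three contributions add up to at most $0.238$ for even $n$ and $0.196$ for odd $n$. This proves the lemma.
\end{proof}

Apply Lemma~\ref{lem:basic}(iv) to $\varphi(x)=p^{(x-y)^2}e^{i\eta x}$ and average over $\eta$. This gives
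\[
n_y\le\sum_xp^{2(x-y)^2}n_x\le1.508\,(1+\Pi).
\]
Since $\|F_M(n)\|^2=\langle\tilde\Phi_m,n_y\tilde\Phi_m\rangle$ and $n\equiv m\pmod2$, Lemma~\ref{lem:rem} implies
\[
\tilde T[K]\ge-0.724p\sum_{m\text{ even}}\langle\Phi_m,(1+\Pi)\Phi_m\rangle-0.302p\sum_{m\text{ odd}}\langle\Phi_m,(1+\Pi)\Phi_m\rangle.
\]
The terms containing $\Pi$ are absorbed by the last term of \eqref{master2}. Hence
\begin{equation}\label{thin}
\|W\Psi\|^2\ge0.112\sum_{m\text{ even}}\|\Phi_m\|^2+0.065p\sum_{m\text{ odd}}\|\Phi_m\|^2\ge\frac{D_1}{40}\langle\Psi,W\Psi\rangle.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:full} and Corollary~\ref{cor:plane}}

For $\alpha^2\le2\ln2$ the theorem follows from \eqref{wide} and $D_1\le1$. For $\alpha^2\ge2\ln2$ it follows from \eqref{thin}.

In the Landau gauge the lowest Landau level of the plane is $L^2(\bR)$. The projection onto relative angular momentum zero is the projection onto functions $h_0((X-X')/\sqrt2)\,u(X+X')$. Let $\Psi\in C_c^\infty(\bR^N)$ be symmetric and put $\Psi_\alpha(x)=\alpha^{N/2}\Psi(\alpha x)$ for $x\in\bZ^N$.

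With the normalization \eqref{W}, the quantities $\langle\Psi_\alpha,W\Psi_\alpha\rangle$ and $\|W\Psi_\alpha\|^2$ are Riemann sums of smooth, rapidly decaying functions. As $\alpha\to0$ they converge to $\langle\Psi,W_{\rm pl}\Psi\rangle$ and $\|W_{\rm pl}\Psi\|^2$. By \eqref{gamma}, $\gamma_m\to0.2856-0.213=0.0726>1/14$. So \eqref{wide} gives $W_{\rm pl}^2\ge\frac1{14}W_{\rm pl}$ on a dense set, and hence everywhere. \qed

\end{document}
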